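\documentclass{amsart}
\usepackage{amsmath,amssymb}
\title[Lebesgue spectrum on the Heisenberg group]{Simple random walk on the Heisenberg group has Lebesgue spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Heis}{\mathbb H}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spec}{\operatorname{spec}}

\begin{document}

\begin{abstract}
The spectral measure of simple random walk on the discrete Heisenberg group is the average, over all frequencies, of the density of states of Harper's operator. At every irrational frequency that density of states is singular. We prove that the average is equivalent to Lebesgue measure on the spectrum, and that the walk is unitarily equivalent to simple random walk on $\Z^2$. The proof first shows that the density of states has dimension zero at almost every frequency. It then deduces that almost every energy level has a velocity as the frequency varies. Finally, counting the zeros of a polynomial shows that almost no level stands still. The results extend to other walks and to the higher Heisenberg groups.
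\end{abstract}
\maketitle

\section{Introduction}\label{S1}

Consider the group $\Heis$ of upper triangular $3\times3$ integer matrices with unit diagonal, its two elementary generators $g_1,g_2$, and the operator
\[A=g_1+g_1^{-1}+g_2+g_2^{-1}\]
on $\ell^2(\Heis)$. Thus $A/4$ is the transition operator of simple random walk. Let $\mu$ be the spectral measure of $A$ at the identity. Fourier analysis on the center gives
\begin{equation}\label{avg}\mu=\int_0^1\mu_\alpha\,d\alpha,\end{equation}
where $\mu_\alpha$ is the density of states of Harper's operator
\begin{equation}\label{harper}(Hu)_l=u_{l+1}+u_{l-1}+2\cos2\pi(\theta+l\alpha)\,u_l,\qquad l\in\Z.\end{equation}
In other words, $\mu$ is the projection of Hofstadter's butterfly, with its natural measure, onto the energy axis. For every irrational $\alpha$ the measure $\mu_\alpha$ lives on a Cantor set of Lebesgue measure zero \cite{Last,AK}. It is known that $\mu$ has no atoms. To our knowledge it has not been known whether $\mu$ has an absolutely continuous part, or whether it has a singular part. Our main result determines $A$ up to unitary equivalence.

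\begin{theorem}\label{T1}
The measure $\mu$ and Lebesgue measure on $[-4,4]$ have the same null sets, and $A$ has uniform infinite multiplicity. In particular, $A$ has purely absolutely continuous spectrum and is unitarily equivalent to the adjacency operator of $\Z^2$.
\end{theorem}

\begin{example}
For the walk modulo a prime $p$, the Fourier transforms are the $p\times p$ matrices $M_p(a)$, $1\le a<p$, studied by Bump, Diaconis, Hicks, Miclo and Widom \cite{BDHMW,Ex}. The matrix $4M_p(a)$ is (\ref{harper}) on $\Z/p\Z$ with $\theta=0$ and $\alpha=a/p$. In \cite{BDHMW} the extreme eigenvalues are bounded, and the bulk is found for fixed $a$: it tends to $\mu_0$, whose density is an elliptic integral. The bulk of the walk itself comes from pooling all $a$, and by the method of moments it tends to $\mu$. Theorem \ref{T1} says that this limit also has a density, positive almost everywhere on $[-4,4]$.
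\end{example}

The first step points in the opposite direction. The measures averaged in (\ref{avg}) are extremely singular.

\begin{theorem}\label{T2}
For almost every $\alpha$, the measure $\mu_\alpha$ is carried by a set of packing dimension zero, and hence of Hausdorff dimension zero.
\end{theorem}

By contrast, Qu and Wang \cite{QW} recently proved that the support of $\mu_\alpha$ has positive Hausdorff dimension for almost every $\alpha$. They expected the same of $\mu_\alpha$ itself \cite[Remark 1.2]{QW}.

A quantitative form of Theorem \ref{T2} shows that most of the mass of the butterfly lies very close to few algebraic curves. This makes it possible to differentiate in $\alpha$. For $0<\nu<1$ let
\[E(\alpha,\nu)=\inf\{y:\mu_\alpha(-\infty,y]\ge\nu\}.\]
By (\ref{avg}), $\mu$ is the image under $E$ of Lebesgue measure on the unit square. The function $E(\cdot,\nu)$ jumps whenever it passes a gap, so we use approximate derivatives, that is, derivatives along a set of density one at the point.

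\begin{theorem}\label{T3}
{\rm(a)} At almost every $(\alpha,\nu)$, the function $E(\cdot,\nu)$ has a finite approximate derivative $v(\alpha,\nu)$.

{\rm(b)} For almost every $\alpha$, every level set $\{\nu:v(\alpha,\nu)=\sigma\}$ has Lebesgue measure zero.
\end{theorem}

Absolute continuity of $\mu$ comes from the case $\sigma=0$.

Section \ref{S2} reviews earlier work and the standard tools. Section \ref{S3} proves an identity on which the rest depends. Theorem \ref{T2} is proved in Section \ref{S4}, Theorem \ref{T3} in Sections \ref{S5}--\ref{S7}, and Theorem \ref{T1} in Section \ref{S8}. The last section treats other walks.

\section{Background}\label{S2}

B\'eguin, Valette and \.Zuk \cite{BVZ} used Harper's operator to find the spectrum, as a set, of a standard walk on $\Heis$. Continuity of $\mu$, with a logarithmic modulus, follows from Craig and Simon \cite{CS}; see also \cite{Shubin}. Grigorchuk and Pittet \cite{GP} exclude eigenvalues for a class of amenable Cayley graphs that contains ours. They ask when the spectral measures in this class are absolutely continuous and when they are singular continuous. Bordenave \cite{Bor} proves logarithmic regularity for many Cayley graphs and reviews what is known about spectral types. Other types do occur: a simple random walk on the lamplighter group has pure point spectrum \cite{GZ}.

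For a fixed irrational frequency, the spectrum of (\ref{harper}) has Hausdorff dimension at most $1/2$ \cite{BJK}. The dimension is zero for a null set of Liouville frequencies \cite{ALSZ}. The principle that a large partial quotient splits the spectrum into exponentially thin Landau levels was made rigorous by Helffer and Sj\"ostrand \cite{HS}, for frequencies whose partial quotients are all large. We need a version that allows arbitrary partial quotients in between.

Below, $c$ and $C$ are positive constants that may change from line to line. A dot denotes the derivative in the frequency, $|X|$ is Lebesgue measure, and \emph{dyadic} means a power of two.

\subsection{Harper's operator}
Let $U,V$ be unitaries with $UV=e^{2\pi i\alpha}VU$, and put $H=U+U^*+V+V^*$. In (\ref{harper}), $U$ is the shift. Another choice is
\begin{equation}\label{mag}(U\phi)(j,k)=\phi(j+1,k),\qquad(V\phi)(j,k)=e^{2\pi i\alpha j}\phi(j,k+1)\end{equation}
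on $\ell^2(\Z^2)$. Here the unit vector at the origin defines a trace $\tau$, for which the monomials $U^jV^k$ are orthonormal, and $\mu_\alpha$ is the distribution of $H$ under $\tau$. Let $\Sigma_\alpha$ be its support. The measure $\mu_\alpha$ is symmetric and weakly continuous in $\alpha$. The measure $\mu_0$ is the law of $2\cos k_1+2\cos k_2$ on the torus, and its density is bounded below on $[-4,4]$.

Let $\alpha$ be irrational and put $L(z)=L_\alpha(z)=\int\log|z-y|\,d\mu_\alpha(y)$. The Thouless formula \cite{AS,CS} identifies $L$ with the Lyapunov exponent, so $L\ge0$ on $\C$. By Oseledets' theorem, for each $z$ and almost every $\theta$ the operator (\ref{harper}) has a solution of $Hu=zu$ with
\begin{equation}\label{osel}l^{-1}\log(|u_l|+|u_{l+1}|)\to L(z)\qquad(l\to\pm\infty).\end{equation}
Two immediate consequences of $L\ge0$ are the Craig--Simon bound
\begin{equation}\label{logH}\mu_\alpha[y-\eta,y+\eta]\le C/\log(1/\eta)\qquad(0<\eta<1)\end{equation}
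and, by the maximum principle, the Bernstein--Walsh bound for a polynomial $R$ of degree $k$:
\begin{equation}\label{BW}|R(z)|\le e^{kL(z)}\max_{\Sigma_\alpha}|R|.\end{equation}

\subsection{Continued fractions}
Write $\alpha=[a_1,a_2,\dots]$, with convergents $p_n/q_n$ and $p_0/q_0=0/1$. Put
\[S_n=a_1+\dots+a_n\le q_n,\qquad\Lambda_n=\log(3+S_n).\]
When $n$ is understood we write $p=p_n$, $q=q_n$, and
\[\delta=\alpha-p/q,\qquad\hbar=q^2|\delta|.\]
Then $(q_{n+1}+q)^{-1}<q|\delta|<q_{n+1}^{-1}$, so $\hbar<1/a_{n+1}$. For $0<k<q_n$, the distance from $k\alpha$ to $\Z$ exceeds $1/(2q_n)$. For $n\ge1$, an interval of at most $q_n$ integers splits into blocks of lengths $q_i$, $i<n$, with at most $a_{i+1}$ blocks for each $i$. The Denjoy--Koksma inequality \cite{Her} says that if $g$ has period one and $|\beta-p_i/q_i|\le q_i^{-2}$, then
\[\Big|\sum_{0\le k<q_i}g(y+k\beta)-q_i\int_0^1g\Big|\le\operatorname{Var}g.\]

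We use four metric facts; for the first three see \cite{IK}. Under Gauss measure the $a_i$ are stationary and exponentially $\psi$-mixing, and $a_i=j$ has probability asymptotic to $1/(j^2\log2)$. Almost surely $n^{-1}\log q_n\to\pi^2/(12\log2)<3/2$ (L\'evy). The inequality $a_n\ge t_n$ almost surely holds infinitely often if $\sum1/t_n=\infty$, and finitely often otherwise (Borel--Bernstein). Finally, by Diamond and Vaaler \cite{DV}, almost surely
\begin{equation}\label{DV}S_n-\max_{i\le n}a_i\le(1+o(1))\,n\log n/\log2.\end{equation}

\section{Chambers' relation at every frequency}\label{S3}

Put $b_k=2\sin\pi k\alpha$. Define monic polynomials by $P_0=1$, $P_1(y)=y$ and
\[P_{k+1}(y)=yP_k(y)-b_k^2P_{k-1}(y).\]
At $\alpha=p/q$, Chambers' relation \cite{Ch} says that $P_q(H)$ equals
\[Y_q=U^q+U^{-q}+V^q+V^{-q}.\]
This section computes $P_k(H)$ for all $k$ and all $\alpha$.

For $r\equiv s\pmod2$ put $W_{r,s}=e^{-\pi i\alpha jk}U^jV^k$, where $j=(r+s)/2$ and $k=(r-s)/2$. With $\gamma=\pi\alpha/2$,
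\begin{equation}\label{weyl}W_{r',s'}W_{r,s}=e^{i\gamma(s'r-r's)}W_{r+r',s+s'},\qquad H=\sum_{r,s=\pm1}W_{r,s}.\end{equation}
Let $\Op$ be the linear map taking $e^{irx+isy}$ to $W_{r,s}$, and put
\[h_k(x)=h_k(x;\alpha)=\prod_{j=0}^{k-1}2\cos\Big(x+\pi\alpha\big(j-\tfrac{k-1}2\big)\Big).\]

\begin{proposition}\label{ident}
For all $k\ge0$, $P_k(H)=\Op\big(h_k(x)h_k(y)\big)$.
\end{proposition}

\begin{proof}
This is clear for $k=0,1$, so we check the recurrence. Put $\phi=k\gamma$. Then
\[h_k(x\pm\gamma)=2\cos(x\pm\phi)\,h_{k-1}(x),\qquad h_{k+1}(x)=2(\cos2x+\cos2\phi)\,h_{k-1}(x).\]
By (\ref{weyl}), $H\Op(h_k(x)h_k(y))=\Op\big(G(x,y)h_{k-1}(x)h_{k-1}(y)\big)$, where
\begin{align*}
G&=\sum_{s=\pm1}2e^{isy}\cos(x+s\phi)\sum_{r=\pm1}2e^{irx}\cos(y-r\phi)\\
&=16\,(\cos^2x\cos^2y\cos^2\phi+\sin^2x\sin^2y\sin^2\phi)\\
&=4(\cos2x+\cos2\phi)(\cos2y+\cos2\phi)+4\sin^22\phi.
\end{align*}
Since $4\sin^22\phi=b_k^2$, this is the recurrence for $P_k$.
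\end{proof}

Let $\|f\|_*$ be the sum of the moduli of the Fourier coefficients of $f$. For fixed $s$, the operator $\sum_r\hat f(r)W_{r,s}$ is a Laurent polynomial in a scalar multiple of $W_{2,0}$, times a unitary, and has norm at most $\|f\|_\infty$. So in every representation
\begin{equation}\label{opnorm}\|\Op(f(x)g(y))\|\le\|f\|_\infty\|g\|_*,\end{equation}
and likewise with the roles of $f$ and $g$ exchanged. In particular
\begin{equation}\label{Pk}\max_{\Sigma_\alpha}|P_k|\le(k+1)\|h_k\|_\infty^2.\end{equation}
We need estimates on products of sines. Related ones appear in \cite{AJ,AB}.

\begin{lemma}\label{sud}
Let $p/q=p_n/q_n$ and $\beta\in\C$. Put $\varepsilon=q^2|\beta-p/q|$ and $f(x)=h_q(x;\beta)-2\cos qx$ for real $x$.

{\rm(a)} If $\varepsilon\le1$, then $\|h_q(\cdot\,;\beta)\|_\infty\le Ce^{C\Lambda_n\varepsilon}$.

{\rm(b)} If $\varepsilon\le1/(2\Lambda_n)$, then $\|f\|_\infty\le C\Lambda_n\varepsilon$ and $\|f\|_*\le C\varepsilon\log2q$.
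\end{lemma}

\begin{proof}
For real $y$ let $j_0\in[0,q)$ be an index for which $y+j_0p/q$ is closest to $\Z$. We claim that for $m\le q$,
\begin{equation}\label{cot}\Big|\sum_{0\le j<m,\ j\ne j_0}\cot\pi(y+jp/q)\Big|\le Cq\Lambda_n.\end{equation}
Put $S=3+S_n$. The points are $1/q$ apart modulo one, so those within $S/q$ of $\Z$ contribute $O(q\log S)$. The others form a Birkhoff sum of an odd function with variation $O(q/S)$. Splitting into at most $S$ blocks and applying Denjoy--Koksma bounds that sum by $Cq$.

(a) Write the factors of $h_q$ as $2\cos(x_j+\eta_j)$, where
\[\eta_j=\pi(\beta-p/q)\big(j-\tfrac{q-1}2\big)=O(\varepsilon/q).\]
The $x_j$ are equally spaced modulo $\pi$. Let $x_{j_0}$ be closest to a zero of the cosine. Its factor is $O(1/q)$, while $\prod_{j\ne j_0}|2\cos x_j|\le q$ because $|\sin qx|\le q|\sin x|$. For $j\ne j_0$, the inequality $|1+w|\le\exp(\Re w+|w|^2/2)$ gives
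\[\log\Big|\frac{\cos(x_j+\eta_j)}{\cos x_j}\Big|\le-\Re\eta_j\tan x_j+C|\eta_j|^2(1+\tan^2x_j).\]
The quadratic terms sum to $O(1)$. By (\ref{cot}) and summation by parts, the linear terms sum to $O(\Lambda_n\varepsilon)$.

(b) The extreme Fourier coefficients of $h_q$ equal $1$. By Gauss's binomial theorem, the coefficient of $e^{i(q-2j)x}$, $0<j<q$, is
\[\frac{\sin\pi q\beta}{\sin\pi j\beta}\prod_{k=1}^{j-1}\frac{\sin\pi(q-k)\beta}{\sin\pi k\beta}.\]
So $f$ vanishes at $\beta=p/q$. The first bound now follows from (a) and the Schwarz lemma on the disc $\varepsilon\le1/\Lambda_n$. The logarithm of the modulus of the $k$th factor is
\[-\pi q\,\Re(\beta-p/q)\cot(\pi kp/q)+O\big(\varepsilon^2q^{-2}\sin^{-2}(\pi kp/q)\big).\]
By (\ref{cot}) the product is bounded. The coefficient is therefore at most $C\varepsilon/(q|\sin(\pi jp/q)|)$ in modulus. Now sum over $j$.
\end{proof}

Insert $h_q=2\cos qx+f$ in Proposition \ref{ident}. The main term is $Y_q$. By (\ref{opnorm}) and Lemma \ref{sud}, if $\hbar\le1/(2\Lambda_n)$ then
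\begin{equation}\label{cham}\|P_q(H)-Y_q\|\le C\hbar\Lambda_n(1+\hbar\log2q).\end{equation}

\begin{lemma}\label{crude}
Let $\alpha$ be irrational.

{\rm(a)} $\|h_{q_n}\|_\infty\le(2q_n)^C$, and $\log\|h_k\|_\infty\le C(1+S_n+n\Lambda_n)$ for $k\le q_n$.

{\rm(b)} Take $q_n$ consecutive indices $k$ in $[0,q_m)$. The product of the $|b_k|$, with $b_0$ omitted if it occurs, is at least $(2q_m)^{-C}$.
\end{lemma}

\begin{proof}
The first bound is Lemma \ref{sud}(a). For the second, split $h_k$ into blocks. A block of length $q_i$ is a translate of $h_{q_i}$, so it contributes at most $C+C\Lambda_n/a_{i+1}$ to the logarithm. For (b), apply Denjoy--Koksma to $\max(\log|2\sin\pi y|,-\log q_m)$. This function has nonnegative mean and variation $O(\log2q_m)$. It is nonpositive at $0$, and it equals $\log|b_k|$ at $k\alpha$ for $0<k<q_m$.
\end{proof}

We will often use the chiral representation of \cite{WZ,BJK}. On $\ell^2(\Z)$ put
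\begin{equation}\label{chiral}(W_{r,s}u)_l=e^{irx_{l+s/2}}u_{l+s},\qquad x_l=\pi\alpha(l+\tfrac12)-\tfrac\pi2.\end{equation}
These unitaries satisfy (\ref{weyl}), and $H$ becomes the Jacobi matrix
\[(Ju)_l=b_{l+1}u_{l+1}+b_lu_{l-1}.\]
Since $b_0=0$, it preserves the half line $l\ge0$. Let $J_k$ be its compression to $[0,k)$, so that $P_k(y)=\det(y-J_k)$. For irrational $\alpha$ and $(r,s)\ne(0,0)$, the diagonal entries of $W_{r,s}$ average to zero. Hence the empirical distribution of the zeros of $P_k$ tends to $\mu_\alpha$.

Because $p(q+1)-q$ is odd, (\ref{chiral}) shows that the only nonzero entries of $Y_q$ are
\begin{equation}\label{Yent}(Y_q)_{l,l+q}=(Y_q)_{l+q,l}=\pm2\sin\xi_l,\qquad\xi_l=\pi q|\delta|\big(l+\tfrac{q+1}2\big).\end{equation}
It also shows that $U^qV^q$ is multiplication by $-e^{\pm2i\xi_l}$, with the sign of $\delta$.

\begin{remark}
Operators with product kernels that commute with a given Hamiltonian are familiar from Baxter's $Q$-operator method, whose connection with Harper's equation is explained in \cite{FK}. Proposition \ref{ident} is in that spirit. We have not seen the identity itself elsewhere.
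\end{remark}

\section{Proof of Theorem \ref{T2}}\label{S4}

Let $\alpha$ be irrational. The solution of $Ju=yu$ on the half line with $u_0=1$ is
\[u_l=u_l(y)=P_l(y)/(b_1\cdots b_l).\]
Qu and Wang \cite{QW} prove power law growth of its partial norms, at every energy and almost every frequency. We need faster growth at most energies. The next lemma shows that the gains from different scales multiply.

\begin{lemma}\label{grow}
Let $0<\rho\le1$, $N=q_{n+1}$, $y\in\Sigma_\alpha$ and $I\subset\{0,\dots,n\}$. Suppose that for all $i\in I$,
\[\|P_{q_i}(J)-Y_{q_i}\|\le\rho/10,\qquad|P_{q_i}(y)|\ge\rho.\]
Put $X=\frac\rho{200}\sum_{i\in I}a_{i+1}$. Then
\[\|u\|_{\ell^2[0,N)}\ge(2N)^{-C}e^X,\qquad\dist(y,\spec J_N)\le(2N)^Ce^{-X}.\]
\end{lemma}

\begin{proof}
Let $m_i=\lfloor\rho a_{i+1}/200\rfloor$ and $R=\prod_{i\in I}P_{q_i}^{m_i}$. Suppose $m_i\ge1$ and $w$ is supported in $[0,m_iq_i]$. The entries of (\ref{Yent}) that act on $w$ have $|\xi_l|\le\pi(m_i+1)/a_{i+1}\le\pi\rho/100$. So
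\[\|P_{q_i}(J)w\|\le\Big(\frac{4\pi}{100}+\frac1{10}\Big)\rho\|w\|\le\frac\rho e\|w\|.\]
Apply the factors of $R(J)$ to the coordinate vector $e_0$ in increasing order of $i$. Since $\sum_{j<i}a_{j+1}q_j\le2q_i$, the factors with index less than $i$ have total degree at most $q_i/100$. The support condition therefore holds at every step, and $\deg R<N$. We get $\|R(J)e_0\|\le(\rho/e)^{\sum m_i}$. On the other hand
\[|\langle u,R(J)e_0\rangle|=|R(y)|\ge\rho^{\sum m_i}.\]
Thus $\|u\|_{\ell^2[0,N)}\ge e^{\sum m_i}\ge e^{X-n-1}$, and $e^{n+1}\le(2N)^C$.

Applying $J_N-y$ to the restriction of $u$ leaves one entry, of modulus
\[|b_Nu_N|=|P_N(y)|/|b_1\cdots b_{N-1}|.\]
This is at most $(2N)^C$ by (\ref{Pk}) and Lemma \ref{crude}, which proves the second bound.
\end{proof}

The partial quotients have infinite mean, so their sum outgrows $\log q_n$. To use this, put
\[I_n=\{1\le i\le n:n^{2/3}\le a_{i+1}\le n^{3/4}\},\qquad R_n=\sum_{i\in I_n}a_{i+1}.\]
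Call $\alpha$ \emph{$n$-regular} if $q_{n+1}\le e^{2n}$, $S_n\le n^3$ and $R_n\ge\frac1{10}n\log n$.

\begin{lemma}\label{reg}
For almost every $\beta\in(0,1)$ there is $n_0(\beta)$ such that, for every integer $N\ge1$, the number $\alpha=1/(N+\beta)$ is $n$-regular for all dyadic $n\ge\max(n_0(\beta),\sqrt N)$.
\end{lemma}

\begin{proof}
We have $q_{n+1}(\alpha)\le(N+1)q_n(\beta)$ and $S_n(\alpha)=N+S_{n-1}(\beta)$. So the first two conditions follow from the theorems of L\'evy and Borel--Bernstein. The sum $R_n$ depends only on $\beta$. Under Gauss measure its mean is asymptotic to $n\log n/(12\log2)$, and $12\log2<10$. By mixing, its variance is $O(n^{7/4})$. Chebyshev's inequality and the Borel--Cantelli lemma finish the proof.
\end{proof}

\begin{proposition}\label{thin}
If $n\ge C$ and $\alpha$ is $n$-regular, there is a union $G_n$ of at most $e^{2n}$ intervals of length $e^{-cn\log n}$ with $\mu_\alpha(G_n)\ge1-Cn^{-1/4}$.
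\end{proposition}

\begin{proof}
For $i\in I_n$, (\ref{cham}) gives $\|P_{q_i}(H)-Y_{q_i}\|\le Cn^{-1/3}\log n$. The operator $Y_{q_i}^2-4$ is a sum of twelve unimodular multiples of monomials $U^jV^k$ with $|j|+|k|=2q_i$. For different $i$ these operators are orthogonal with respect to $\tau$. Hence
\[\Big\|\sum_{i\in I_n}a_{i+1}(P_{q_i}^2-4)\Big\|_{L^2(\mu_\alpha)}\le12(n^{3/4}R_n)^{1/2}+CR_nn^{-1/3}\log n\le CR_nn^{-1/8}.\]
So $\sum_{I_n}a_{i+1}P_{q_i}(y)^2\ge3R_n$ outside a set of $\mu_\alpha$-measure $Cn^{-1/4}$. Take such a $y\in\Sigma_\alpha$ and put $I=\{i\in I_n:|P_{q_i}(y)|\ge1\}$. Since $P_{q_i}^2\le17$ on $\Sigma_\alpha$, we have $\sum_Ia_{i+1}\ge R_n/8$. Now apply Lemma \ref{grow} with $\rho=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Almost every $\alpha$ is $n$-regular for all large dyadic $n$. By the Borel--Cantelli lemma, $\mu_\alpha$ is then carried by $\bigcup_m\bigcap_{n\ge m}G_n$, with $n$ dyadic. Given a small $\varepsilon$, the least dyadic $n$ with $e^{-cn\log n}\le\varepsilon$ is $o(\log(1/\varepsilon))$. So each intersection is covered by $\varepsilon^{-o(1)}$ intervals of length $\varepsilon$ and has upper box dimension zero. The union therefore has packing dimension zero.
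\end{proof}

\section{Differentiating in the frequency}\label{S5}

This section proves Theorem \ref{T3}(a). For dyadic $M\ge2$ put
\[D_M(\alpha,\nu)=E(\alpha,\nu+4/M)-E(\alpha,\nu-4/M),\]
with $D_M=\infty$ if $\nu\pm4/M$ leaves $(0,1)$. This is nonincreasing in $M$. The preimage of an interval under $E(\alpha,\cdot)$ is an interval. So if $G$ is a union of $K$ intervals of length at most $\eta$, then
\begin{equation}\label{obs}|\{\nu:E(\alpha,\nu)\in G,\ D_M(\alpha,\nu)>\eta\}|\le8K/M.\end{equation}
For $0<\eta\le1$ define
\[\Omega(M,\eta)=\{(\alpha,\nu):D_{M'}(\alpha,\nu)\le\min(\eta,M'^{-8})\text{ for all dyadic }M'\ge M\}.\]

\begin{corollary}\label{full}
Let $m\ge C$ be dyadic, and suppose $\alpha$ is $n$-regular for all dyadic $n\ge m$. If $M\ge e^{3m}$, then $(\alpha,\nu)\in\Omega(M,1)$ for all $\nu$ outside a set of measure $Cm^{-1/4}$. In particular, the sets $\Omega(M,1)$ increase to a set of full measure.
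\end{corollary}

\begin{proof}
Let $n\ge m$ be dyadic. By Proposition \ref{thin} and (\ref{obs}), outside a set of $\nu$ of measure $Cn^{-1/4}+8e^{-n}$ we have $D_{M'}\le e^{-cn\log n}\le M'^{-8}$ whenever $e^{3n}\le M'\le e^{6n}$. Sum over $n$.
\end{proof}

A \emph{branch of size $D$} is a continuous function $\lambda$ on $[0,1]$ such that $\lambda(\alpha)$ is an eigenvalue of a Hermitian matrix $B(\alpha)$ of order at most $D$, whose entries are Laurent polynomials in $e^{\pi i\alpha}$ of degree at most $D$. By Rellich's theorem a branch consists of finitely many analytic pieces. Where two branches are very close, their derivatives are usually close.

\begin{lemma}\label{bez}
If $\lambda,\lambda'$ are branches of size $D$, then $\lambda-\lambda'=y$ has at most $2D^3$ solutions for all but finitely many $y$. Consequently
\[\int_{\{|\lambda-\lambda'|\le\eta\}}|\dot\lambda-\dot\lambda'|\,d\alpha\le4D^3\eta.\]
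\end{lemma}

\begin{proof}
The solutions are zeros of $\det(B\otimes1-1\otimes B'-y)$. This Laurent polynomial has degree at most $D^3$, and it vanishes identically for only finitely many $y$. By the area formula, the displayed integral is the integral over $|y|\le\eta$ of the number of solutions.
\end{proof}

Let $B_M(\alpha)$ be the compression of $H$, in the representation (\ref{mag}), to the square $[0,M)^2$. Let $E_M(\alpha,\nu)$ be its $\lceil M^2\nu\rceil$th smallest eigenvalue. For each $\nu$ this is a branch of size $M^2$.

Compressions to translated squares are conjugate by diagonal unitaries. So $B_{kM}$ differs from a direct sum of $k^2$ matrices conjugate to $B_M$ by a matrix of rank at most $4k^2M$. As $k\to\infty$, the eigenvalue distribution of $B_{kM}$ tends to $\mu_\alpha$. The distribution functions of $B_M$ and $\mu_\alpha$ therefore differ by at most $4/M$, and
\begin{equation}\label{box}E(\alpha,\nu-4/M)\le E_M(\alpha,\nu)\le E(\alpha,\nu+4/M).\end{equation}

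\begin{lemma}\label{lusin}
There is a Borel function $F=F_{M,\eta}(\alpha,\nu)$, absolutely continuous in $\alpha$, which equals $E$ on $\Omega(M,\eta)$ and satisfies, for every $\nu$,
\[\sup_\alpha|F-E_M|+\int_0^1|\dot F-\dot E_M|\,d\alpha\le C\eta^{1/8}.\]
\end{lemma}

\begin{proof}
For dyadic $M'\ge M$, let $g_{M'}$ be $E_{2M'}-E_{M'}$ truncated at $\pm\min(\eta,M'^{-8})$. This level is at most $\eta^{1/8}M'^{-7}$, so Lemma \ref{bez} gives $\int|\dot g_{M'}|\,d\alpha\le C\eta^{1/8}/M'$. Put $F=E_M+\sum g_{M'}$. By (\ref{box}), on $\Omega(M,\eta)$ no truncation takes place and $E_{M'}\to E$.
\end{proof}

For fixed $\nu$, almost every point of the section of $\Omega(M,\eta)$ is a density point at which $F$ is differentiable. So the approximate derivative $v$ exists and
\begin{equation}\label{vF}v=\dot F_{M,\eta}\quad\text{almost everywhere on }\Omega(M,\eta).\end{equation}
With Corollary \ref{full}, this proves Theorem \ref{T3}(a).

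\section{The commutative torus as a limit}\label{S6}

To find $v$ we look at a single very large partial quotient. Call a sequence of pairs $(\alpha,n)$, with $\alpha$ irrational, \emph{steep} if $\hbar\log2q\to0$. Limits in this section are along a steep sequence. Write $P=P_q$, $T=P(H)$ and $Y=Y_q$.

Since $\Lambda_n\le2\log2q$, Proposition \ref{ident} and Lemma \ref{sud}(b) give
\begin{equation}\label{l1}T-Y=\sum_{|r|,|s|\le q}c_{r,s}W_{r,s},\qquad\sum|c_{r,s}|\le C\hbar\log2q\to0.\end{equation}
Also $U^qV^q=e^{\pm2\pi i\hbar}V^qU^q$, so $U^q$ and $V^q$ commute in the limit. We regard them as the coordinates $e^{ik_1}$ and $e^{ik_2}$ on a torus.

\subsection{Bands}
Put $L_0(t)=\int\log|t-y|\,d\mu_0(y)$.

\begin{lemma}\label{lyap}
$qL_\alpha(z)-L_0(P(z))\to0$, uniformly as $P(z)$ ranges over a compact subset of $\C\setminus[-4,4]$.
\end{lemma}

\begin{proof}
Use the representation (\ref{harper}). There $V^q$ is multiplication by $e^{i\theta_l}$ with $\theta_l=2\pi q(\theta+l\delta)$, and each term of (\ref{l1}) is a weighted shift by at most $q$ sites. Let $t=P(z)$ and take $u$ as in (\ref{osel}), so that $Tu=tu$. If $L(z)>0$, then $u_l^*=\sup_{j\le l}|u_j|$ is finite, and (\ref{l1}) gives $u^*_{l+q}\le Cu_l^*+o(1)u^*_{l+q}$. Thus $qL(z)$ is bounded.

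Define $\kappa(k)>0$ by $t-2\cos k=\zeta+\zeta^{-1}$ with $|\zeta|=e^{\kappa(k)}$. By Jensen's formula, the mean of $\kappa$ is $L_0(t)$. Write $qL(z)=\sigma L_0(t)$. If the lemma fails, we may pass to a subsequence on which $t$ and $\sigma\ge0$ converge and the limit of $\sigma$ is not $1$.

Define a weight by $w_0=1$ and $w_{l+1}/w_l=\exp(\sigma\kappa(\theta_l)/q)$. The $\theta_l$ are equidistributed modulo $2\pi$, so $|u_l/w_l|\le e^{o(|l|)}$ as $|l|\to\infty$. The bounded band matrix $w^{-1}Tw-t$ annihilates $u/w$. Cutting $u/w$ off on suitable long intervals (Shnol's argument) shows that this matrix is not bounded below on $\ell^2(\Z)$.

On the other hand, $\theta_l$ changes by $O(\hbar)$ over $q$ sites, so in norm
\[w^{-1}Tw-t=e^{\sigma\kappa(\theta_l)}U^q+e^{-\sigma\kappa(\theta_l)}U^{-q}+2\cos\theta_l-t+o(1).\]
The corresponding function on the torus is
\[e^{\sigma\kappa(k_2)+ik_1}+e^{-\sigma\kappa(k_2)-ik_1}+2\cos k_2-t.\]
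At the limiting $t$ and $\sigma$ it is smooth and has no zeros, since $\sigma\ne\pm1$. Its reciprocal thus has an absolutely convergent Fourier series. Substituting $U^q$ and $V^q$ in that series gives a bounded sequence of operators whose product with $w^{-1}Tw-t$ tends to $1$ in norm. This is a contradiction.
\end{proof}

The zeros $y_1<\dots<y_q$ of $P$ are the eigenvalues of $J_q$. Let $\phi_j$ be the branch of $P^{-1}$ with $\phi_j(0)=y_j$.

\begin{proposition}\label{bands}
Fix $\rho>0$. Eventually every $\phi_j$ is defined and univalent on $|t|<4-\rho$, and $qL(y_j)\le C$. For each compact interval $K\subset(-4,4)$,
\[q\,\mu_\alpha(\phi_j(K))\to\mu_0(K)\quad\text{uniformly in }j.\]
\end{proposition}

\begin{proof}
By Lemma \ref{lyap} and the maximum principle, $qL(z)$ is bounded when $P(z)$ is bounded. In particular $qL(y_j)\le C$.

As $P$ has simple real zeros, $\log P$ maps the upper half plane conformally onto a horizontal strip of width $q\pi$ with $q-1$ equally spaced slits. There is one slit for each critical point $y$, running from $-\infty$ to real part $\log|P(y)|$. Suppose $0<P(y)\le4-\rho$ along a subsequence; the other sign is symmetric. Then $P^{-1}$ has a branch $\phi$ from $\C\setminus(-\infty,4-\rho]$ into the upper half plane. The functions $qL\circ\phi$ are harmonic and locally bounded, and they tend to $L_0$ off the real axis. So $L_0$ is harmonic near $(4-\rho,4)$, which is false. Hence eventually no critical value lies in $|t|<4-\rho$, and the first claim follows.

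On this disc the functions $qL\circ\phi_j$ are subharmonic and uniformly bounded, and they tend to $L_0$ off the real axis, uniformly in $j$. So their Riesz measures converge. These are the pullbacks of $q\mu_\alpha$, and the limit $\mu_0$ has no atoms.
\end{proof}

\subsection{The motion of Landau levels}
For $0<|t|<4$, the curve $2\cos k_1+2\cos k_2=t$ is a single periodic orbit of the Hamiltonian flow of the left side. Let $\omega_t$ be its invariant probability measure. On the curve, $|\cos\frac{k_1+k_2}2|\ge|t|/4$. So we may define $\vartheta\in(-\frac\pi2,\frac\pi2)$ by $e^{2i\vartheta}=e^{i(k_1+k_2)}$, and then $\cos\vartheta\ge|t|/4$. Put
\[\Gamma(t)=\int\vartheta\tan\vartheta\,d\omega_t.\]
We need only that $\Gamma$ is even, continuous and positive, and tends to $0$ as $|t|\to4$.

Let $T_{q,N}(\beta)$ be the compression of $P_q(J)$ to $[0,N)$, with both $P_q$ and $J$ taken at frequency $\beta$.

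\begin{proposition}\label{virial}
Fix $\rho>0$ and let $N=q_{n+1}$. Let $t(\beta)$ be an eigenvalue of $T_{q,N}(\beta)$, analytic near $\beta=\alpha$, and suppose $t=t(\alpha)$ satisfies $\rho\le|t|\le4-\rho$. Then, uniformly over such eigenvalues,
\[\delta\,\dot t(\alpha)=-t\,\Gamma(t)+o(1).\]
\end{proposition}

\begin{proof}
It is enough to treat subsequences on which $t$ converges and $\delta$ has a fixed sign. We work in the chiral representation. There is a unit eigenvector $\psi$ with $\dot t=\langle\psi,\dot T_{q,N}\psi\rangle$. Let $Y^{(N)}$ be the compression of $Y$ to $[0,N)$.

The coefficient bound in (\ref{l1}) also holds at complex frequencies $\beta$ with $|\beta-\alpha|\le|\delta|$. For these $\beta$, and $|r|\le q$, the entries (\ref{chiral}) on $[0,N)$ are bounded, because $qN|\delta|<1$. So $T_{q,N}-Y^{(N)}$ tends to zero uniformly on this disc, and Cauchy's estimate gives
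\begin{equation}\label{HF}\delta\,\dot t=\langle\psi,\delta\dot Y^{(N)}\psi\rangle+o(1).\end{equation}

Extend $\psi$ by zero. Along a subsequence, the numbers $\langle\psi,U^{jq}V^{kq}\psi\rangle$ converge to a positive definite function of $(j,k)$. Let $\omega$ be the probability measure on the torus with these moments. We show that $\omega=\omega_t$, for the limiting $t$.

The vector $(T-t)\psi$ is supported in $[N,N+q)$. Since $qN|\delta|\to1$, the entries (\ref{Yent}) that connect this interval to $[0,N)$ tend to zero. Hence $\|(Y-t)\psi\|\to0$, and $\omega$ lives on the level curve. Recall that $U^qV^q=-e^{\pm2i\xi_l}$, and that $0<\xi_l<\pi+o(1)$ on $[0,N)$. So the law of $\xi_l$ under $|\psi_l|^2$ tends to the law of $\frac\pi2\pm\vartheta$ under $\omega$. This law is carried by $\{\sin\xi\ge\rho/4\}$. Choose $\chi\in C_c^\infty(0,\pi)$ equal to one near that set, and let $\chi$ also denote multiplication by $\chi(\xi_l)$.

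Let $G=U^{jq}V^{kq}$ with $j,k$ fixed. Eventually $G\chi\psi$ and $\chi G^*\psi$ vanish on $[N,N+q)$, so
\[0=\langle\psi,[T,G\chi]\psi\rangle=\langle\psi,[T,G]\chi\psi\rangle+\langle\psi,G[T,\chi]\psi\rangle.\]
The commutator $[T,\chi]$ has norm $O(\hbar)$ and acts only where $\psi$ has vanishing mass. So the last term is $o(\hbar)$. By (\ref{weyl}), $\|[W_{r,s},G]\|=O(\hbar)$ for $|r|,|s|\le q$. So $\|[T-Y,G]\|=o(\hbar)$ by (\ref{l1}). It follows that $\hbar^{-1}\langle\psi,[Y,G]\psi\rangle\to0$. Up to a nonzero constant, this limit is the $\omega$-integral of the Poisson bracket of $2\cos k_1+2\cos k_2$ with $e^{i(jk_1+kk_2)}$. Thus $\omega$ is invariant under the flow, and $\omega=\omega_t$.

By (\ref{Yent}), the entries of $\delta\dot Y^{(N)}$ are bounded, and they are $\xi_l\cot\xi_l$ times those of $Y^{(N)}$. So (\ref{HF}) becomes
\[\delta\,\dot t=\langle\psi,(\chi\,\xi\cot\xi)\,Y\psi\rangle+o(1)=-t\int\Big(\vartheta\pm\frac\pi2\Big)\tan\vartheta\,d\omega_t+o(1).\]
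The symmetry $(k_1,k_2)\mapsto(-k_1,-k_2)$ preserves $\omega_t$ and removes the term with $\pi/2$.
\end{proof}

\section{Counting zeros}\label{S7}

This section proves Theorem \ref{T3}(b). Here is the idea. Proposition \ref{virial} gives the velocity of $P(E)$, but $P$ itself depends on $\alpha$, and this could cancel the motion of $E$. Suppose the levels in a band all had velocity $\sigma$. Then the polynomial $\delta(\dot P+\sigma P')$ would follow the function $-t\Gamma(t)$ of $t=P(y)$ across the band. After adding a suitable multiple of $P$, it would have three zeros there. A polynomial of degree $q$ cannot do this in most of $q$ bands, and the same count works locally.

Put $\ell_n=n\log n$ and $\eta_n=\exp(-\ell_n\sqrt{\log\log n})$. Let $M_n$ be the least dyadic number exceeding $e^{3n}$.

\begin{lemma}\label{typ}
Almost every $\alpha$ has the following properties.

{\rm(a)} $q_{n+2}\le e^{2n}$ for large $n$, and for infinitely many $n$
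\begin{equation}\label{special}a_{n+1}\ge\ell_n\log\log n,\qquad S_n\le2\ell_n.\end{equation}

{\rm(b)} The set of $\nu$ with $(\alpha,\nu)\notin\Omega(M_n,1)$ has measure tending to zero. So does the set of $\nu$ with $(\alpha,\nu)\in\Omega(M_n,\eta_n)$ and $|v-\dot E_{M_n}|>\eta_n^{1/16}$.

{\rm(c)} For large $n$, all integers $q,N\le e^{2n}$, all $\nu$, and each ordered eigenvalue $t$ of $T_{q,N}$, the functions $E_{M_n}$ and $t$ are analytic near $\alpha$, and at $\alpha$
\[|P_q(E_{M_n})-t|\le\eta_n^{1/2}\quad\Longrightarrow\quad\Big|\frac d{d\alpha}\big(P_q(E_{M_n})-t\big)\Big|\le1.\]
\end{lemma}

\begin{proof}
(a) The first claim follows from L\'evy's theorem. The first inequality of (\ref{special}) holds infinitely often by Borel--Bernstein. For large such $n$, (\ref{DV}) at $n+1$ forces $a_{n+1}$ to be the largest partial quotient so far, and then gives $S_n\le2\ell_n$.

(b) The first claim is Corollary \ref{full}. By Lemma \ref{lusin} and (\ref{vF}), the second set has area at most $C\eta_n^{1/16}$ in the square. This is summable.

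(c) There are $e^{O(n)}$ pairs of branches to consider, each of size $e^{O(n)}$. By Lemma \ref{bez}, the statement fails on a set of $\alpha$ of measure at most $e^{Cn}\eta_n^{1/2}$. This is summable too.
\end{proof}

Fix such an $\alpha$ and let $n\to\infty$ through (\ref{special}). This sequence is steep. Drop the subscript from $\ell_n,\eta_n,M_n$, and put $N=q_{n+1}$. Note that
\[\ell=o(\log(1/\eta)),\qquad\log(1/\eta)=o(a_{n+1}).\]
By Lemma \ref{crude}(a),
\begin{equation}\label{hk}\|h_k\|_\infty\le e^{C\ell}\qquad(k\le q).\end{equation}

\begin{lemma}\label{quasi}
For large $n$, if $y\in\Sigma_\alpha$ and $|P(y)|\ge1$, then
\[\dist(y,\spec J_N)\le\eta/2,\qquad\dist(P(y),\spec T_{q,N})\le\eta.\]
\end{lemma}

\begin{proof}
Lemma \ref{grow} with $I=\{n\}$ gives the first bound, and $\|u\|_{\ell^2[0,N)}\ge e^{ca_{n+1}}$. Now $P(J)u=P(y)u$ on the half line, $\|P(J)\|\le5$, and $P(J)$ has range $q$. So it suffices to show that $|u_l|\le e^{C\ell}$ for $N\le l<N+q$.

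For such $l$ we have $\|h_l\|_\infty\le\|h_N\|_\infty\|h_{l-N}\|_\infty\le e^{C\ell}$. So $|P_l(y)|\le e^{C\ell}$ by (\ref{Pk}). Lemma \ref{crude}(b), applied to $[0,N)$ and $[N,N+q)$ inside $[0,q_{n+2})$, gives $|b_1\cdots b_{N+q-1}|\ge e^{-Cn}$. The product $b_{l+1}\cdots b_{N+q-1}$ is a value of some $h_k$ with $k<q$. By (\ref{hk}), therefore, $|b_1\cdots b_l|\ge e^{-C\ell}$.
\end{proof}

Let $K_1=[1,2]$ and $\kappa=\frac12\min_{K_1}\Gamma$. Choose a nondegenerate compact interval $K_2\subset(2,4)$ on which $\Gamma\le\kappa/2$. Choose $0<\rho<1/2$ with $K_2\subset(2,4-\rho)$. Call the disjoint intervals $\phi_j([-4+\rho,4-\rho])$ \emph{bands}. Each band contains four \emph{pieces}, $\phi_j(\pm K_1)$ and $\phi_j(\pm K_2)$. By Proposition \ref{bands} each piece eventually has $\mu_\alpha$-measure at least $c_0/q$, for an absolute $c_0>0$.

\begin{lemma}\label{wide}
All but $o(q)$ bands satisfy $|P'|\le C\eta^{-1/20}$ throughout and contain the $\eta$-neighborhoods of their pieces.
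\end{lemma}

\begin{proof}
By (\ref{BW}), (\ref{Pk}), (\ref{hk}) and $qL(y_j)\le C$, we have $|P_k(y_j)|\le e^{C\ell}$ for $k<q$. The $P_k$ are monic, so Vandermonde's formula and Hadamard's inequality give
\[\prod_j|P'(y_j)|=\det\big(P_k(y_j)\big)_{0\le k<q,\ 1\le j\le q}^2\le e^{Cq\ell}.\]
Since $|P(z)|\ge1$ for $|z|\ge5$, each $\phi_j$ maps the unit disc into $|z|<5$. Hence $|P'(y_j)|\ge1/5$. By Markov's inequality, $|P'(y_j)|\le\eta^{-1/20}$ for all but $o(q)$ indices $j$. For these $j$, Koebe's distortion theorem on $|t|<4-\rho/2$ gives $|\phi_j'|\ge c\eta^{1/20}$ on $[-4+\rho,4-\rho]$. Both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}(b)]
Suppose $\{\nu:v(\alpha,\nu)=\sigma\}$ has positive measure. Choose an interval $\mathcal I\subset(0,1)$ in which its complement has relative measure less than $c_0/2$. Since $\mu_\alpha$ has no atoms, $\mathcal I$ corresponds under $E(\alpha,\cdot)$ to a closed interval $\mathcal J$ with $\mu_\alpha(\mathcal J)=|\mathcal I|$. We count the zeros in $\mathcal J$ of
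\[\Psi=\kappa P+\delta(\dot P+\sigma P').\]

\emph{Lower bound.} Call $\nu$ good if $(\alpha,\nu)\in\Omega(M,\eta)$ and $|\dot E_M-\sigma|\le\eta^{1/16}$. By Lemma \ref{quasi} and (\ref{obs}), the set of $\nu$ with $|P(E)|\ge1$ and $D_M>\eta$ has measure at most $8N/M\to0$. Together with Lemma \ref{typ}(b), this shows that the $\nu\in\mathcal I$ which have $|P(E)|\ge1$ and are not good have measure at most $c_0|\mathcal I|/2+o(1)$.

The zeros of $P$ are equidistributed with respect to $\mu_\alpha$, so $(|\mathcal I|+o(1))q$ bands lie in $\mathcal J$. Each piece has mass at least $c_0/q$. So at least $(|\mathcal I|/2-o(1))q$ of these bands satisfy Lemma \ref{wide} and contain, in each of their four pieces, a point $E(\alpha,\nu)$ with $\nu$ good.

Take such a point $E$, and put $t=P(E)$ and $y=E_M(\alpha,\nu)$. Then $|y-E|\le\eta$, so $y$ is in the band and $|P(y)-t|\le C\eta^{19/20}$. By Lemma \ref{quasi} there is an eigenvalue $t_1$ of $T_{q,N}$ with $|t_1-t|\le\eta$. Lemma \ref{typ}(c) gives
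\[|\dot P(y)+P'(y)\dot E_M-\dot t_1|\le1.\]
Also $|P'(y)(\dot E_M-\sigma)|\le C\eta^{1/16-1/20}\to0$. Multiplying by $\delta$ and using Proposition \ref{virial}, we get
\[\Psi(y)=t\,(\kappa-\Gamma(t))+o(1).\]
For $t$ in $-K_2,-K_1,K_1,K_2$ the main term is bounded away from zero, with signs $-,+,-,+$. So $\Psi$ has three zeros in the band. In all it has at least $(\frac32|\mathcal I|-o(1))q$ zeros in $\mathcal J$.

\emph{Upper bound.} We have
\[\frac{\Psi(z)}{\kappa P(z)}=1+\frac\delta\kappa\sum_{j=1}^q\frac{\sigma-\dot y_j}{z-y_j},\qquad|\dot y_j|\le\|\dot J_q\|\le4\pi q.\]
Since $q^2|\delta|\to0$, this ratio tends to $1$ uniformly outside any complex neighborhood of $[-4,4]$. So the $q$ zeros of $\Psi$ approach $[-4,4]$. Comparing logarithmic derivatives near infinity shows that their empirical moments have the same limits as those of the zeros of $P$. Their empirical distribution therefore tends to $\mu_\alpha$, and at most $(|\mathcal I|+o(1))q$ of them lie in $\mathcal J$. This contradicts the lower bound.
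\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S8}

\subsection{Absolute continuity}\label{ac}
Let $Z$ be a Borel set with $|Z|=0$. An absolutely continuous function has derivative zero almost everywhere on the preimage of $Z$. Apply this to $F_{M,1}(\cdot,\nu)$. By (\ref{vF}) and Corollary \ref{full}, $v=0$ almost everywhere on $E^{-1}(Z)$. By Theorem \ref{T3}(b) and Fubini's theorem, $\{v=0\}$ is null. So $\mu(Z)=|E^{-1}(Z)|=0$.

\subsection{Positivity of the density}
Here we use small frequencies, where the Landau levels sweep across all energies. Let $Z$ be a Borel set with $\mu(Z)=0$. Fix $0<\rho<1$ and an interval $K\subset[2\rho,4-2\rho]$. Constants may now depend on $\rho$, but not on $K$. We show that
\begin{equation}\label{goal}\mu_0(K)\le C|K\setminus Z|.\end{equation}
Then $Z$ has no density point in $(0,4)$. By symmetry it has none in $(-4,0)$, and $|Z\cap[-4,4]|=0$.

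Let $m\to\infty$, and for $\alpha\in\mathcal A=(\frac1{2m},\frac1m)$ put $N=a_1=\lfloor1/\alpha\rfloor$. Call the eigenvalues of $J_N$ \emph{levels}. The pairs $(\alpha,0)$ are steep, with $q=1$, $\delta=\alpha$, $P(y)=y$ and $T_{1,N}=J_N$. By Proposition \ref{virial}, a level $\lambda$ in $K$ satisfies
\begin{equation}\label{speed}-Cm\le\dot\lambda\le-cm.\end{equation}
The number of levels above a given $y\in K$ lies between $0$ and $2m$. It drops at every crossing of $y$, and by interlacing it changes by at most one when $N$ changes. So there are at most $3m$ crossings, and the area formula gives
\begin{equation}\label{sweep}\int_{\mathcal A}\#\{\text{levels in }K\setminus Z\}\,d\alpha\le C|K\setminus Z|.\end{equation}

Let $M$ be the least dyadic number exceeding $m^2$. Choose $\eta$ between $e^{-c_1m}$ and $2e^{-c_1m}$, where $c_1=\rho/400$, so that $\pm2\eta$ are not exceptional values in Lemma \ref{bez} for any level and any $E_M$. By Lemma \ref{grow} with $I=\{0\}$, every point of $\Sigma_\alpha\cap[\rho,4]$ is within $\eta/2$ of a level.

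Put $\Omega=\Omega(M,\eta)$. In $\mathcal A\times(0,1)$, the set $\{E\ge\rho\}\setminus\Omega$ has area $o(1/m)$. Indeed, by (\ref{obs}) the set where $E\ge\rho$ and $D_M>\eta$ has area $O(m^{-2})$. By Lemma \ref{reg} and Corollary \ref{full}, all but area $o(1/m)$ lies in $\Omega(M_1,1)$ for some $M_1\le e^{C\sqrt m}$. Finally, $\eta\le M'^{-8}$ for $M'\le M_1$.

Let $\lambda=\lambda(\alpha,\nu)$ be the largest level in $[E_M-2\eta,E_M+2\eta]$. Let $\mathcal S\subset\mathcal A\times(0,1)$ be the set where it exists and lies in $K$. On $\Omega$ we have $|E-E_M|\le\eta$. Using (\ref{box}), the last paragraph, and $\mu_\alpha\to\mu_0$, we get
\begin{equation}\label{Ssize}|\mathcal S|\ge\frac{\mu_0(K)-o(1)}{2m},\qquad|\mathcal S\setminus\Omega|=o(1/m).\end{equation}
On $\mathcal S\cap\Omega$ we have $|E-\lambda|\le3\eta$. By (\ref{logH}), the $3\eta$-neighborhood of a level has $\mu_\alpha$-measure at most $C/m$. So (\ref{sweep}) gives
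\begin{equation}\label{notZ}|\mathcal S\cap\{\lambda\notin Z\}|\le C|K\setminus Z|/m+o(1/m).\end{equation}

It remains to treat $\lambda\in Z$. Fix $\nu$. Cut $\mathcal A$ where $N$ changes, where a level meets an endpoint of $K$, and where a level equals $E_M\pm2\eta$. This writes the section of $\mathcal S$, up to a finite set, as a union of at most $m^C$ intervals, on each of which $\lambda$ is a single branch. Let $F=F_{M,\eta}$. By Lemmas \ref{bez} and \ref{lusin}, on each interval $|F-\lambda|\le C\eta^{1/8}$ and $\int|\dot F-\dot\lambda|\,d\alpha\le m^C\eta^{1/8}$. Moreover
\[\int1_Z(\lambda)\dot\lambda\,d\alpha=\int1_Z(F)\dot F\,d\alpha+O(\eta^{1/8}),\]
since the two integrals are the increments of a primitive of $1_Z$ along $\lambda$ and along $F$. Sum over the intervals, integrate in $\nu$, and use (\ref{speed}). This gives
\[cm\,|\mathcal S\cap\{\lambda\in Z\}|\le Cm\,|\mathcal S\cap\{F\in Z\}|+m^C\eta^{1/8}.\]
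But $F=E$ on $\Omega$, and $E^{-1}(Z)$ is null. So $|\mathcal S\cap\{\lambda\in Z\}|=o(1/m)$. With (\ref{Ssize}) and (\ref{notZ}), this proves (\ref{goal}).

\subsection{Multiplicity}
The operator $A$ commutes with the von Neumann algebra of right translations. That algebra is a direct integral, over irrational $\alpha$, of factors of type $\mathrm{II}_1$ (see \cite{Shubin}). So it contains a unital copy of every matrix algebra $M_k(\C)$. If $A$ had finite multiplicity $k$ on a set $Z$ with $\mu(Z)>0$, then $M_{k+1}(\C)$ would embed unitally in $L^\infty(Z,\mu)\otimes M_k(\C)$, which is impossible.

The adjacency operator of $\Z^2$ is multiplication by $2\cos k_1+2\cos k_2$ on the torus. Decomposing along level curves shows that it too has Lebesgue spectrum of uniform infinite multiplicity on $[-4,4]$. This completes the proof of Theorem \ref{T1}.

\section{Other walks}\label{S9}

Section \ref{S8} used Theorem \ref{T3}(b) only for $\sigma=0$. The full statement gives more. Let $\Heis_d$ be the discrete Heisenberg group of dimension $2d+1$. It has generators $g_1,\dots,g_{2d}$. The commutators $[g_{2i-1},g_{2i}]$ all equal one generator of the center, and the other pairs commute.

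\begin{theorem}\label{T4}
Let $Q$ be a symmetric, finitely supported probability measure on $\Heis_d$. Suppose that $Q(g_i)>0$ for all $i$, and that $Q$ is supported on the $g_i^{\pm1}$ and the center. Then convolution by $Q$ on $\ell^2(\Heis_d)$ has purely absolutely continuous spectrum.
\end{theorem}

\begin{proof}
At frequency $\alpha$ the operator is
\[f(\alpha)+\sum_{i=1}^d\big(w_i(U_i+U_i^*)+w_i'(V_i+V_i^*)\big),\]
where $f$ is a trigonometric polynomial and $w_i,w_i'>0$. The $d$ summands commute and are independent under the trace.

Suppose $w_i\ne w_i'$ for some $i$. Avila and Damanik \cite{AD} prove that the almost Mathieu operator with noncritical coupling has an absolutely continuous density of states at every irrational frequency. So the law of the $i$th summand is absolutely continuous. The same then holds for the sum, and for its average over $\alpha$.

Otherwise the spectral measure is the image of Lebesgue measure on $(0,1)^{d+1}$ under $f(\alpha)+\sum w_iE(\alpha,\nu_i)$. On sets increasing to full measure, this function agrees with $f(\alpha)+\sum w_iF_{M,1}(\alpha,\nu_i)$, which is absolutely continuous in $\alpha$. Its derivative there is $\dot f(\alpha)+\sum w_iv(\alpha,\nu_i)$. For almost every $\alpha$ and fixed $\nu_2,\dots,\nu_d$, Theorem \ref{T3}(b) shows that this vanishes only for a null set of $\nu_1$. The argument of Section \ref{ac} now applies.
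\end{proof}

\begin{remark}
Theorem \ref{T4} covers the walk on $\Heis$ generated by $g_1$, $g_2$ and their commutator. The proofs give no pointwise bounds on the densities. They also do not treat arbitrary generating sets, because Proposition \ref{ident} uses the nearest neighbor form of $H$.
\end{remark}

\end{document}
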